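# Cyclotomic double affine Hecke algebras and affine parabolic category $\mathcal O$: the functor of coinvariants is an equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We twist the functor of orbifold affine coinvariants of Varagnolo and Vasserot by a character. We prove that it identifies a highest weight subquotient of an affine parabolic category $\mathcal O$ with the corresponding subquotient of the category $\mathcal O$ of a cyclotomic rational double affine Hecke algebra, whenever both are defined. The parabolic type and the non-critical level are arbitrary. We also disprove their conjecture on projective modules, and prove it under an explicit condition.

## Introduction

Let $\mathbf H$ be the cyclotomic rational double affine Hecke algebra (DAHA) of $W=\mathfrak S_n\ltimes(\mathbb Z/\ell\mathbb Z)^n$, and let $\mathcal H$ be its category $\mathcal O$. Let $\nu$ be a composition of $m$ with $\ell$ parts. Varagnolo and Vasserot [VV] defined a functor $\mathfrak E$ from a parabolic category $\hat{\mathcal O}$ of $\widehat{\mathfrak{gl}}_m$, of type $\nu$, to $\mathcal H$. It extends Suzuki's functor for $\ell=1$. They showed that it takes standard modules to standard modules or to zero, and that it is exact on standardly filtered modules. They conjectured that it preserves indecomposable projective modules [VV, conj. 7.10]. They also conjectured that, for another choice of highest weights, a truncation of $\hat{\mathcal O}$ is equivalent to $\mathcal H$ [VV, conj. 8.8].

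The second conjecture was proved by Rouquier, Shan, Varagnolo and Vasserot [RSVV], and by Losev [L] for large $m$. See also [GL] for irrational levels and [W] for the multiplicities. The proofs in [RSVV] and [L] require a negative level and $\nu_p\geqslant n$ for all $p$. They obtain the equivalence from the uniqueness of highest weight covers, and they do not relate it to $\mathfrak E$. At positive level and for $\ell=1$, Suzuki [Su] announced the computation of $\mathfrak E$ on integrable simple modules. Analogous functors in finite type are studied in [AS], [BK], [Fu].

In this paper we twist $\mathfrak E$ by a character of the Levi subalgebra, so that the parameters of $\mathbf H$ no longer depend on $\nu$. Let $\mathcal P$ be the set of $\ell$-partitions of $n$ whose $p$-th component has at most $\nu_p$ rows. It labels standard modules on both sides. Our main result is Theorem 6.1.

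> *If $\Gamma\subset\mathcal P$ is convex in the posets of $\hat{\mathcal O}$ and of $\mathcal H$, then $\mathfrak E$ induces an equivalence of highest weight categories $\hat{\mathcal O}[\Gamma]\to\mathcal H[\Gamma]$.*

Convexity is the condition under which the two subquotients are defined, and there is no other hypothesis. Further, $\mathcal P$ is always a disjoint union of explicit sets $\Gamma_r$ to which the theorem applies. Here are some consequences.

- The equivalence in [VV, conj. 8.8] is given by the functor of coinvariants. For arbitrary parts $\nu_p$, the truncated category is a quotient of $\mathcal H$, and $\mathfrak E$ embeds it fully faithfully.
- At positive level, for suitable $\nu$, the functor $\mathfrak E$ is an exact quotient functor onto $\mathcal H$.
- Every category $\mathcal H$ whose parameter $h$ is nonzero is obtained in one of these two ways.
- Conjecture 7.10 of [VV] holds if $\nu$ is sufficiently balanced. We show separately that it is false in general, already for $n=1$.

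We do not treat the critical level, for which see [P], and we do not compare our equivalence with that of [RSVV].

The proof is independent of [RSVV] and [L]. It uses no categorical action, no KZ functor and no Kazhdan–Lusztig tensor product. As in Rouquier's work [R], we deform the parameters, and we show that $\mathfrak E$ preserves costandard modules. This rests on two computations. First, the Jantzen sum formulas of the two categories agree. Second, the natural map from invariants to coinvariants is an explicit function of the Dunkl–Opdam elements.

The first two sections introduce the categories and the functor. The third one contains the sum formula, and the fourth one describes the convex sets. The second computation is in Section 5, and the main theorem is in Section 6. The last two sections give the applications. Two calculations are postponed to the appendix.

## Contents

0. Notations
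1. The cyclotomic rational DAHA and the affine category $\mathcal O$
2. Definition of the functor $\mathfrak E$
3. The Jantzen sum formula
4. Convex sets of weights
5. The functor $\mathfrak E$ and the costandard modules
6. The functor $\mathfrak E$ is an equivalence
7. Negative and positive levels
8. The functor $\mathfrak E$ and the projective modules

A. Appendix

## 0. Notations

**0.1. Parameters.** Fix integers $\ell,n\geqslant1$ and $\nu\in\mathbb N^\ell$ with sum $m\geqslant1$. Put $\nu_{p+\ell}=\nu_p$. Fix $\kappa\in\mathbb C^\times$ and complex numbers $s_p$, $p\in\mathbb Z$, such that $s_{p+\ell}=s_p-\kappa$. Put
$$b_p=s_p-\nu_p.$$
The symbol $\equiv$ means congruence modulo $\ell$. A subset of a poset is an *ideal* if it is closed downwards, and a *coideal* if it is closed upwards. It is *convex* if it contains every element lying between two of its elements.

**0.2. Weights and boxes.** An *affine weight* is a tuple of integers $\lambda=(\lambda_{p,i})$, with $1\leqslant p\leqslant\ell$ and $1\leqslant i\leqslant\nu_p$, which is non-increasing in $i$. Write $|\lambda|$ for its sum. We regard $\mathcal P$ both as a set of affine weights and as a subset of the set $\mathcal P^\ell_n$ of $\ell$-partitions of $n$.

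Let $\mathcal B$ be the quotient of $\mathbb C\times\mathbb Z$ by the relation $(\gamma,p)\sim(\gamma-\kappa,p+\ell)$. The box in row $i$ and column $j$ of the $p$-th component is regarded as the point $(s_p+j-i,p)$ of $\mathcal B$. A row with $\lambda_{p,i}<0$ consists of the boxes with $\lambda_{p,i}<j\leqslant0$, counted with the sign $-1$.

For a function $f$ on $\mathcal B$, let $f(\lambda)$ be the signed sum of its values on the boxes of $\lambda$. We use the functions
$$\theta(\gamma,p)=\gamma+p\kappa/\ell,\qquad N(\gamma,p)=\#\{q<p\,;\,b_q=\gamma\},\qquad N'(\gamma,p)=\#\{q\leqslant p\,;\,b_q=\gamma\}.$$
Here $q$ runs over $\mathbb Z$. The two sets are finite because $\kappa\neq0$.

## 1. The cyclotomic rational DAHA and the affine category $\mathcal O$

This section contains no new results. We present the two algebras in a parallel way.

**1.1. The algebra $\mathbf H$.** Let $\varepsilon$ be a primitive $\ell$-th root of unity. A vector of a $W$-module has $i$-th *colour* $c_i=p\in\mathbb Z/\ell\mathbb Z$ if the generator of the $i$-th cyclic factor acts on it by $\varepsilon^{-p}$. Functions of the colours are elements of $\mathbb CW$. A condition in square brackets denotes the corresponding idempotent. For $i\neq j$ put
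$$t_{ij}=(ij)[c_i=c_j],\qquad t'_{ij}=(ij)[c_i=c_j+1].$$

The algebra $\mathbf H$ is generated by $W$ and two commuting families $x_1,\dots,x_n$ and $y_1,\dots,y_n$, each permuted by $\mathfrak S_n$. The element $x_i$ raises $c_i$ by one, $y_i$ lowers it by one, and both preserve the other colours. The remaining relations are
$$[y_i,x_j]=-t'_{ij}\quad(i\neq j),\qquad [y_i,x_i]=s_{c_i}-s_{c_i+1}+\sum_{j\neq i}t_{ij}.\tag{1.1}$$
After dividing $y_i$ by $\kappa/\ell$, this is the algebra $\mathbf H_{h,H}$ of [VV, sec. 1.2] with
$$h=1/\kappa,\qquad h_{-p}=(s_p-s_{p+1})/\kappa-1/\ell.\tag{1.2}$$
All parameters with $h\neq0$ arise in this way. Let $\mathfrak X_\lambda$ be the simple $W$-module whose component of colour $p$ is $\lambda_p$. It is labelled by $\lambda^\circ$ in [VV].

The Dunkl–Opdam elements
$$z_i=x_iy_i+\sum_{j<i}t_{ij}$$
commute with each other and with the colours. The polynomials in the $z_i$ and $c_i$ which are symmetric under simultaneous permutations commute with $W$. Let $\varpi$ be the cycle $i\mapsto i+1$, and put $\Phi=\varpi x_n$. Then, for $i<n$,
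$$z_{i+1}\Phi=\Phi z_i,\quad c_{i+1}\Phi=\Phi c_i,\quad z_1\Phi=\Phi(z_n+s_{c_n}-s_{c_n+1}),\quad c_1\Phi=\Phi(c_n+1).\tag{1.3}$$
These facts follow from (1.1); see [DO, sec. 3] and [G, sec. 4].

We record an eigenvalue $(z,p)$ of $(z_i,c_i)$ as the point $(z+s_p,p)\in\mathcal B$. On a copy of $\mathfrak X_\lambda$ killed by the $y_i$, the $z_i$ act as the Jucys–Murphy elements. So the joint eigenvalues there are orderings of the boxes of $\lambda$.

**1.2. The algebra $\mathbf U$.** Let $V=V_1\oplus\dots\oplus V_\ell$ with $\dim V_p=\nu_p$, and put $V_{p+\ell}=V_p$. Fix a compatible basis. Let $L=\prod_{p=1}^\ell GL(V_p)$, and let $E_\lambda$ be its simple module of highest weight $\lambda$. Let $\mathbf U$ be the algebra generated by the elements $\xi t^j$, with $\xi\in\mathfrak{gl}(V)$ and $j\in\mathbb Z$, subject to
$$[\xi t^j,\zeta t^k]=[\xi,\zeta]t^{j+k}+j\,\delta_{j+k,0}\big((\kappa-m)\operatorname{tr}(\xi\zeta)+\operatorname{tr}\xi\operatorname{tr}\zeta\big).$$
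Put $\rho=(m,\dots,1)$. Let $\chi$ be the weight such that the $p$-th block of $\chi+\rho$ is $(s_p,s_p-1,\dots,b_p+1)$. It takes a constant value $\chi_p$ on this block.

For $a\in\mathbb Z$ put $\mathfrak g_a=\bigoplus_{p=1}^\ell\operatorname{Hom}(V_{p+a},V_p)$. For $\xi\in\operatorname{Hom}(V_q,V_p)$, with $1\leqslant p,q\leqslant\ell$ and $a=q-p+j\ell$, put
$$\xi^{(a)}=\xi t^j-\delta_{a,0}\,\chi_p\operatorname{tr}\xi.$$
Then
$$[\xi^{(a)},\zeta^{(a')}]=[\xi,\zeta]^{(a+a')}+\delta_{a+a',0}\,\omega_a(\xi,\zeta).$$
Here $\omega_0=0$. For $a>0$, $\xi\in\mathfrak g_a$ and $\zeta\in\operatorname{Hom}(V_p,V_{p+a})$ we have
$$\omega_a(\xi,\zeta)=(s_p-s_{p+a}-\nu_p-\dots-\nu_{p+a-1})\operatorname{tr}(\xi\zeta)+(a/\ell)\operatorname{tr}\xi\operatorname{tr}\zeta.\tag{1.4}$$
A sum over $\xi\in\mathfrak g_a$ is always a sum over a basis. The dual basis of $\mathfrak g_{-a}$ for the trace form is denoted by $\xi^*$.

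**1.3. The categories $\mathcal O$.** Let $A$ be $\mathbf U$ or $\mathbf H$. It is graded by *depth*: $\xi^{(-a)}$ has depth $a$, and $x_i$, $y_i$ have depths $1$, $-1$. It has a triangular decomposition
$$A=U(\mathfrak n^-)\otimes A^0\otimes U(\mathfrak n^+).$$
Here $\mathfrak n^-$ and $\mathfrak n^+$ are spanned by the generators of positive and of negative depth, and $A^0$ is $U(\mathfrak g_0^{(0)})$ or $\mathbb CW$; see [EG] for $\mathbf H$. In the first case we only consider $A^0$-modules which are rational $L$-modules. The *weights* of $A$ are the affine weights, or the elements of $\mathcal P^\ell_n$. When treating both cases together we also write $E_\lambda$ for $\mathfrak X_\lambda$.

Let $\mathcal O$ be the category of the $A$-modules in which each vector is killed by all elements of $U(\mathfrak n^+)$ of sufficiently negative depth. We write $\hat{\mathcal O}$ for $A=\mathbf U$ and $\mathcal H$ for $A=\mathbf H$. Thus $\hat{\mathcal O}$ is the part of the affine parabolic category $\mathcal O$ with weights in $\chi+\mathbb Z^m$.

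Let $\Delta_\lambda$ be the standard module induced from $E_\lambda$, and let $S_\lambda$ be its top. Let $\nabla_\lambda$ be the graded dual of $\Delta_\lambda$ for the anti-involution $\tau$ defined as follows. On $\mathbf U$ it takes $\xi^{(a)}$ to $({}^t\xi)^{(-a)}$. On $\mathbf H$ it exchanges $x_i$ and $y_i$, fixes the colours and inverts the permutations. Let $\iota_\lambda:\Delta_\lambda\to\nabla_\lambda$ be the map which is the identity in depth $0$. A superscript $\mathbf H$ indicates a module in $\mathcal H$.

There is an operator $\Theta$ on the modules in $\mathcal O$ with two properties. It satisfies $[\Theta,u]=(d\kappa/\ell)u$ for $u$ of depth $d$. It acts by $\theta(\lambda)$ on any copy of $E_\lambda$ killed by $\mathfrak n^+$. For $\mathbf H$ it is the Euler element $\sum_i(z_i+s_{c_i}+c_i\kappa/\ell)$. For $\mathbf U$ it is $\kappa L_0+\sum_{p=1}^\ell(p\kappa/\ell+m/2)\operatorname{id}_{V_p}$ plus a constant, where $L_0$ is the Sugawara operator [K, sec. 12.8].

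We give the weights of $A$ the smallest order such that $\mu\leqslant\lambda$ whenever $S_\mu$ is a subquotient of $\Delta_\lambda$.

**1.4. Subquotients.** Let $\Gamma$ be a finite convex set of weights. Choose an ideal $I\supset\Gamma$ such that $I\setminus\Gamma$ is an ideal. Let $\mathcal O_I$ be the category of the modules whose simple subquotients have their weights in $I$. Let $\mathcal O^\Delta[\Gamma]$ be the exact category of the modules with a finite standard flag whose weights lie in $\Gamma$. The following facts are standard.

(a) For $\gamma\in\Gamma$, the module $S_\gamma$ has a projective cover $P_\gamma$ in $\mathcal O_I$. It lies in $\mathcal O^\Delta[\Gamma]$, and $\Delta_\lambda$ occurs $[\Delta_\lambda:S_\gamma]$ times in its flag for each $\lambda\in\Gamma$.

(b) Put $P=\bigoplus_\gamma P_\gamma$. The finitely generated $\operatorname{End}(P)^{\rm op}$-modules form a highest weight category $\mathcal O[\Gamma]$, which does not depend on $I$. The functor $j^*=\operatorname{Hom}(P,-)$ is exact on $\mathcal O_I$, with kernel $\mathcal O_{I\setminus\Gamma}$. It takes $\Delta_\gamma$ and $\nabla_\gamma$ to the standard and costandard objects.

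(c) The functor $j^*$ and its left adjoint $j_!$ restrict to inverse equivalences between $\mathcal O^\Delta[\Gamma]$ and the exact category of standardly filtered objects of $\mathcal O[\Gamma]$.

(d) The same holds if the parameters are deformed over $\mathbb C[[\hbar]]$, compatibly with reduction modulo $\hbar$.

See [RW], [Fi], [GGOR, sec. 2], [CPS] and [R, sec. 4.1]. To construct $P_\gamma$, one induces the tensor product of $E_\gamma$ with a large finite dimensional graded quotient of $U(\mathfrak n^+)$. One then takes the largest quotient lying in $\mathcal O_I$, and an indecomposable summand of it. This summand stabilizes because $\Gamma$ is finite. The sign of the level plays no role.

## 2. Definition of the functor $\mathfrak E$

**2.1. Coinvariants.** Regard $V^*$ as a space of row vectors, and give $V_p^*$ the colour $p$. Then $(V^*)^{\otimes n}$ is a $W$-module. Let
$$X=\mathbb C[x_1,\dots,x_n]\otimes(V^*)^{\otimes n}$$
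be the $\mathbf H$-module induced from it, with the $y_i$ acting by zero on $(V^*)^{\otimes n}$. Write $D_i$ for the action of $y_i$ on $X$. Write $w\xi_i$ for right multiplication by the matrix $\xi$ on the $i$-th tensor factor. For $w\in(V^*)^{\otimes n}$ we have
$$\sum_{\xi\in\mathfrak g_a}w\,\xi_i^*\xi_j=\begin{cases}(ij)[c_i=c_j+a]\,w&\text{if }i\neq j,\\ \nu_{c_i-a}\,w&\text{if }i=j.\end{cases}\tag{2.1}$$

The Lie algebra $\mathfrak q^-=\mathfrak g_0^{(0)}\oplus\mathfrak n^-\subset\mathbf U$ acts on $X$ on the right by $w\cdot\xi^{(-a)}=\sum_ix_i^aw\xi_i$. This action commutes with $W$ and with the $x_i$. For $M\in\hat{\mathcal O}$ put
$$\mathfrak E(M)=X\otimes_{U(\mathfrak q^-)}M,$$
$$y_i(w\otimes v)=D_iw\otimes v+\sum_{a\geqslant1}\sum_{\xi\in\mathfrak g_a}x_i^{a-1}w\xi_i^*\otimes\xi^{(a)}v.\tag{2.2}$$

**2.2. Proposition.** *(a) Formula (2.2) makes $\mathfrak E(M)$ an $\mathbf H$-module.*

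*(b) The functor $\mathfrak E$ is right exact, and it is exact on standardly filtered modules. We have $\mathfrak E(\Delta_\lambda)=\Delta^{\mathbf H}_\lambda$ if $\lambda\in\mathcal P$, and $\mathfrak E(\Delta_\lambda)=0$ otherwise.*

*(c) The module $\mathfrak E(M)$ lies in $\mathcal H$. Each of its simple subquotients occurs in some $\Delta_\lambda^{\mathbf H}$ such that $\lambda\in\mathcal P$ and $S_\lambda$ is a subquotient of $M$.*

*Proof.* Part (a) is proved in Section A.1.

A standardly filtered module is free over $U(\mathfrak n^-)$, and taking $L$-coinvariants is exact. This gives the exactness in (b). We have $\mathfrak E(\Delta_\lambda)=(X\otimes E_\lambda)_L$. By Schur–Weyl duality this is $\mathbb C[x_1,\dots,x_n]\otimes\mathfrak X_\lambda$ if $\lambda\in\mathcal P$, and zero otherwise. The $y_i$ kill its part of depth $0$. This proves (b).

For (c), note that $M$ has an exhaustive ascending filtration by quotients of standard modules, and that $\mathfrak E$ commutes with direct limits. ∎

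**2.3. Remarks.** (a) Suppose that $s_p-s_{p+1}=\nu_p+(\kappa-m)/\ell$ for all $p$. Then, for a suitable $s_1$, the weight $\chi$ is the weight $\pi$ of [VV, sec. 6.1], and $\mathfrak E$ is the functor defined there. In that case Proposition 2.2 is due to [VV]. Here $\chi$ is arbitrary.

(b) As in [P], we include the term $\operatorname{tr}\xi\operatorname{tr}\zeta$ in the cocycle, so that the Sugawara relations hold on the centre of $\mathfrak{gl}_m$. For $\kappa\neq m$ this only rescales the positive modes of the Heisenberg subalgebra. It changes neither $\hat{\mathcal O}$ nor the spaces of coinvariants.

## 3. The Jantzen sum formula

In this section $A$ is either of the two algebras.

**3.1. Deformation.** Put $R=\mathbb C[[\hbar]]$. Choose $u_p=u_{p+\ell}\in\mathbb C$ such that $1,u_1,\dots,u_\ell$ are linearly independent over $\mathbb Q$. Deform $\kappa$ to $\kappa+\hbar$, and $s_p$ to $s_p+(u_p-p/\ell)\hbar$. Sections 1 and 2 remain valid over $R$, which we indicate by a subscript. The orders and the functions $N$, $N'$ always refer to the undeformed parameters.

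Characters are graded by depth and take their values in the representation ring of $A^0$. The symbol $\langle d\rangle$ is a shift of depth, and $\mathsf p_j$ is the $j$-th Adams operation, which multiplies depths by $j$. Define integers $m_{\lambda\mu d}$ and affine functions $F_{\lambda\mu d}$ of the parameters by
$$\sum_{j\geqslant1}\mathsf p_j[\mathfrak n^-]\cdot[E_\lambda]=\sum_{\mu,\ d>0}m_{\lambda\mu d}[E_\mu]\langle d\rangle,\qquad F_{\lambda\mu d}=\theta(\lambda)-\theta(\mu)+d\kappa/\ell.$$
For given $\lambda$ and $\mu$, at most one $d>0$ satisfies $F_{\lambda\mu d}=0$ at the undeformed parameters. Put $J_{\lambda\mu}=m_{\lambda\mu d}$ for this $d$, and $J_{\lambda\mu}=0$ if there is none.

**3.2. Proposition.** *The map $\iota_{\lambda,R}$ is injective. Its cokernel $Q_\lambda$ has finite length over $R$ in each depth, and*
$$\operatorname{ch}Q_\lambda=\sum_\mu J_{\lambda\mu}\operatorname{ch}\Delta_\mu\langle d\rangle,$$
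*where $d$ is determined by $\mu$ as above.*

For $\mathbf U$ this is the formula of Jantzen and Kac–Kazhdan [KK]. Their method applies to $\mathbf H$ as well, and we give the proof in Section A.2. For $\mathbf H$, compare the norm formulas in [DO] and [G].

**3.3. Moves.** A *site* is a point $(\gamma,p)\in\mathcal B$ with $\gamma\in s_p+\mathbb Z$. The sites form $\ell$ *runners*, indexed by $p$ modulo $\ell$. A site is *high* if $\gamma-b_p>0$, and *low* otherwise.

A weight $\lambda$ is encoded by placing beads at the sites $(\lambda_{p,i}+s_p-i+1,p)$. Here $1\leqslant i\leqslant\nu_p$ for $\mathbf U$, and $i\geqslant1$ for $\mathbf H$. An element of $\mathcal P$ has the same beads on the high sites in both cases. Its low sites are all empty for $\mathbf U$ and all occupied for $\mathbf H$. This property characterizes $\mathcal P$ among the weights with $|\lambda|=n$.

Let $p<p'$ and $k'-k\in\mathbb Z_{>0}$. The *move* $(k,k';p,p')$ first slides a bead from $(k',p)$ to the empty site $(k,p)$. Then it slides a bead from $(k,p')$ to the empty site $(k',p')$. Its *sign* is $-1$ to the power of the number of beads jumped over. Moves which differ by the relation defining $\mathcal B$ are identified.

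Since $\kappa\neq0$, the four sites of a move are distinct. The move replaces the boxes $(\gamma,p)$ by the boxes $(\gamma,p')$, for $\gamma=k,k+1,\dots,k'-1$. We call it *simple* if $p\not\equiv p'$ or $k'-k\notin\kappa\mathbb Z$.

**3.4. Proposition.** *(a) The integer $J_{\lambda\mu}$ is the sum of the signs of the moves from $\lambda$ to $\mu$.*

*(b) If $\lambda,\mu\in\mathcal P$, then $J_{\lambda\mu}$ is the same for $\mathbf U$ and for $\mathbf H$.*

*(c) The order $\leqslant$ is generated by the pairs $(\mu,\lambda)$ such that $J_{\lambda\mu}\neq0$.*

*(d) If there is a simple move from $\lambda$ to $\mu$, then $\mu<\lambda$.*

*Proof.* (a) Let $\mathsf u_{p,j}$ and $\mathsf d_{p,j}$ be the operators which slide one bead of the runner $p$ up, respectively down, by $j$ steps to an empty site, in all possible ways and with signs. We claim that the part of depth $d$ of $\sum_j\mathsf p_j[\mathfrak n^-]$ acts on the representation ring as
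$$\sum_{ja=d}\ \sum_{p=1}^\ell\mathsf u_{p+a,j}\,\mathsf d_{p,j}.\tag{3.1}$$

For $\mathbf U$ we have $\mathfrak g_{-a}=\bigoplus_pV_{p+a}\otimes V_p^*$. By Weyl's character formula, $\mathsf p_j[V_p]$ and $\mathsf p_j[V_p^*]$ act as $\mathsf u_{p,j}$ and $\mathsf d_{p,j}$. This gives (3.1).

For $\mathbf H$, the value of $\mathsf p_d[\mathfrak n^-]$ at $w\in W$ is the trace of $w^d$ on $\mathfrak n^-$. A cycle of $w$ of length $j$ and cycle product $\varepsilon^i$ contributes $j\varepsilon^{-ia}$ if $d=ja$, and $0$ if $j\nmid d$. The characteristic map [M, ch. I, app. B] takes $\mathfrak X_\lambda$ to a product of Schur functions in $\ell$ alphabets. It attaches to such a cycle the function $\sum_p\varepsilon^{ip}\mathsf p_j^{(p)}$, where $\mathsf p_j^{(p)}$ is the power sum in the $p$-th alphabet. Hence multiplication by $\mathsf p_d[\mathfrak n^-]$ becomes the derivation
$$\sum_{ja=d}\sum_{p=1}^\ell\mathsf p_j^{(p+a)}\,j\,\partial/\partial\mathsf p_j^{(p)}.$$
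This is (3.1), by the Murnaghan–Nakayama rule. The same operator occurs in the sum formula for cyclotomic $q$-Schur algebras [JM].

A term of (3.1) slides one bead from $(k+j,p)$ to $(k,p)$, and then one bead from $(k'',p+a)$ to $(k''+j,p+a)$. For such a term we have $F_{\lambda\mu d}=j(k-k'')$. This vanishes exactly when the term is a move.

(b) A move between elements of $\mathcal P$ involves only high sites, and so do the beads it jumps over.

(c) We have $Q_\lambda/\hbar Q_\lambda=\nabla_\lambda/S_\lambda$. So $Q_\lambda$ has the same simple subquotients as the radical of $\Delta_\lambda$. By Proposition 3.2, each of them occurs, in smaller depth, in some $\Delta_\mu$ with $J_{\lambda\mu}\neq0$. By induction on the depth, $\leqslant$ is contained in the order generated by these pairs. Conversely, $\operatorname{ch}Q_\lambda$ is a combination of characters of simple modules of weights $<\lambda$, hence of standard modules of weights $<\lambda$.

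(d) By (a) and (c), it suffices to show that there is no other move from $\lambda$ to $\mu$. This is clear if $p\not\equiv p'$. Suppose that $p\equiv p'$. Another move would match the two beads with the two arrival sites in the other way, so it would take the bead at $(k,p')$ to $(k,p)$. In any move on a single runner, the arrival site of one bead and the departure site of the other differ by an element of $\kappa\mathbb Z$. So $k'-k\in\kappa\mathbb Z$, a contradiction. ∎

## 4. Convex sets of weights

**4.1. The sets $\Gamma_r$.** For $r\in\mathbb Z$ put
$$\Gamma_r=\{\lambda\in\mathcal P\,;\,N(\lambda)=r\}.$$
For each of the two algebras, let $I_r$ be the set of weights $\sigma$ such that $|\sigma|=n$, $N(\sigma)\geqslant r$ and $N'(\sigma)\geqslant r$.

**4.2. Proposition.** *(a) For both algebras, $I_r$ and $I_r\setminus\Gamma_r$ are ideals. Hence $\Gamma_r$ is convex for both orders.*

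*(b) Let $\Gamma\subset\mathcal P$ be convex for both orders. If $\lambda,\mu\in\Gamma$ are comparable for one of them, then $N(\lambda)=N(\mu)$.*

*Proof.* (a) A move preserves $|\sigma|$ and does not decrease $N$ or $N'$. By Proposition 3.4, the same holds when we go down in either order.

The integer $N'(\sigma)-N(\sigma)$ is the signed number of boxes of $\sigma$ of the form $(b_p,p)$. An $\ell$-partition has such a box iff some $\sigma_p$ has more than $\nu_p$ rows. An affine weight has one iff it has a negative entry, and then all such boxes are negative. Thus $\Gamma_r$ is the subset of $I_r$ on which $N=N'=r$. This proves (a).

(b) By Proposition 3.4 and convexity, we may assume that there is a move $(k,k';p,p')$ from $\lambda$ to $\mu$. Suppose that $N(\lambda)\neq N(\mu)$. Then $b_q\in\{k,\dots,k'-1\}$ for some $q$ with $p\leqslant q<p'$. The four sites of the move are high, so $q\neq p$. The site $(k,q)$ is low and the site $(k',q)$ is high. We shall find, for one of the two algebras, simple moves $\lambda\to\sigma\to\mu$ with $\sigma\notin\mathcal P$. By Proposition 3.4(d) this contradicts convexity.

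*Case 1: either $k'-k\notin\kappa\mathbb Z$, or $q\not\equiv p$ and $q\not\equiv p'$.* Then $(k',q)$ differs from the four sites, and the moves $(k,k';p,q)$ and $(k,k';q,p')$ are simple. If $(k',q)$ is empty in $\lambda$, we perform them in this order for $\mathbf H$. If it is occupied, we perform them in the opposite order for $\mathbf U$.

*Case 2: $k'-k\in\kappa\mathbb Z$ and $q\equiv p$.* Since $b_q-b_p$ is a positive integer, $\kappa$ is a negative rational number. We have $p'\not\equiv p$, since otherwise $(k,p')$ would be low.

Let $e=-a\kappa$ be the positive generator of $\mathbb Z\cap\kappa\mathbb Z$, and put $\ell'=a\ell$. Then $(\gamma,u)\sim(\gamma+e,u+\ell')$, and $q-p$ is a positive multiple of $\ell'$. Write $k'-k=je$. Let $i\geqslant1$ be maximal such that $p+i\ell'<p'$. The site $(k-ie,p)$ is low because $q\leqslant p+i\ell'$, and the site $(k'+ie,p')$ is high. Consider the simple moves
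$$(k-ie,\,k';\ p,\ p'-i\ell'),\qquad (k',\,k'+ie;\ p',\ p+(i+j)\ell').$$
The first one slides $(k',p)$ to $(k-ie,p)$ and $(k,p')$ to $(k'+ie,p')$. The second one slides $(k'+ie,p')$ to $(k',p')$ and $(k-ie,p)$ to $(k,p)$. If $(k'+ie,p')$ is empty in $\lambda$, we perform them in this order for $\mathbf U$. If it is occupied, we perform them in the opposite order for $\mathbf H$.

*Case 3: $k'-k\in\kappa\mathbb Z$ and $q\equiv p'$.* Change the sign of all the indices $p$. This replaces $\kappa$ by $-\kappa$ and reverses all moves, so it brings us back to Case 2. ∎

## 5. The functor $\mathfrak E$ and the costandard modules

**5.1. The map $\alpha_\lambda$.** Let $\lambda\in\mathcal P$. The module $\mathfrak E(\nabla_\lambda)$ is graded, it lives in depths $\geqslant0$, and its part of depth $0$ is $\mathfrak X_\lambda$. So there is a unique graded $\mathbf H$-linear map
$$\alpha_\lambda:\mathfrak E(\nabla_\lambda)\to\nabla^{\mathbf H}_\lambda$$
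which is the identity in depth $0$. It is also defined over $R$, compatibly with reduction modulo $\hbar$.

**5.2. Proposition.** *If $\lambda,\mu\in\Gamma_r$, then $S_\mu^{\mathbf H}$ is not a subquotient of the cokernel of $\alpha_\lambda$.*

*Proof.* Let $\mathfrak F$ be the graded dual of $\mathfrak E(\nabla_\lambda)$, and let $\beta:\Delta_\lambda^{\mathbf H}\to\mathfrak F$ be the dual of $\alpha_\lambda$. We must show that $S^{\mathbf H}_\mu$ is not a subquotient of $\operatorname{Ker}\beta$. Put
$$K=\nu_{c_n}+\sum_{j<n}t_{jn}\in\mathbb CW.$$

*Step 1: a map from invariants to coinvariants.* An element of $\mathfrak F$ of depth $d$ is a linear map $f:X\to\Delta_\lambda$. It takes depth $k$ to depth $d-k$, and it satisfies $f(w\cdot u)=\tau(u)f(w)$ for $u\in\mathfrak q^-$. By (2.2) we have
$$(y_if)(w)=f(x_iw),\qquad (x_if)(w)=f(D_iw)+\sum_{a\geqslant1}\sum_{\xi\in\mathfrak g_a}\tau(\xi^{(a)})\,f(x_i^{a-1}w\xi_i^*).$$
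Define
$$\phi:\mathfrak F\to\mathfrak E(\Delta_\lambda)=\Delta_\lambda^{\mathbf H},\qquad\phi(f)=\sum_ww\otimes f(w),$$
where $w$ runs over the standard basis of $(V^*)^{\otimes n}$. This map is graded and $W$-linear. In depth $0$ it is the canonical isomorphism from the $L$-invariants of $(V^*)^{\otimes n}\otimes E_\lambda$ to the $L$-coinvariants.

Let us compute $\phi(x_nf)$. We have $D_nw=0$ for each basis vector $w$. Move $\tau(\xi^{(a)})$ across the tensor sign, and transpose $\xi_n^*$ in the sum over $w$. With $\eta={}^t\xi$ we get
$$\phi(x_nf)=\sum_{a\geqslant1}\sum_{j=1}^nx_j^a\sum_w\sum_{\eta\in\mathfrak g_{-a}}w\,\eta_n^*\eta_j\otimes(y_n^{a-1}f)(w).$$
Now apply (2.1), together with
$$x_j^a(jn)[c_j=c_n+a]=t_{jn}x_n^a,\qquad x_n^a\nu_{c_n+a}=\nu_{c_n}x_n^a.$$
It follows that the endomorphism $\psi=\phi\circ\beta$ of $\Delta_\lambda^{\mathbf H}$ satisfies
$$\psi\,x_n=K\sum_{a\geqslant1}x_n^a\,\psi\,y_n^{a-1}.\tag{5.1}$$
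It is graded and $W$-linear, and it is a nonzero scalar in depth $0$. These properties and (5.1) determine $\psi$ up to a scalar, by induction on the depth.

*Step 2: an auxiliary operator.* We work first in $\Delta^{\mathbf H}_{\lambda,R}[\hbar^{-1}]$, with the deformed parameters. The part of depth $d+1$ is the $W$-span of the image under $\Phi$ of the part of depth $d$. So (1.3) gives the following description. Each joint generalized eigenvalue of the pairs $(z_i,c_i)$ is an ordering of the points $(\gamma,p+k)$, where $(\gamma,p)$ runs over the boxes of $\lambda$ and $k\geqslant0$ depends on the box.

By the choice of the $u_p$, such a point $\pi=(\gamma,p+k)$ determines $(\gamma,p)$ and $k$. So we may put
$$g_\pi(z)=\prod_{q=p}^{p+k-1}(z+s_{p+k}-b_q).$$
Let $G$ be the operator which acts as $\prod_ig_{\pi_i}(z_i)$ on the joint generalized eigenspace of $(\pi_1,\dots,\pi_n)$. It is the identity in depth $0$. By interpolation, in each depth it agrees with a symmetric polynomial in the pairs $(z_i,c_i)$. Hence it commutes with $W$. By (1.3) we have $G\Phi=\Phi G(z_n+\nu_{c_n})$, that is,
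$$Gx_n=x_nG\,(K+x_ny_n).\tag{5.2}$$
By (5.2) and induction on the depth, $G$ preserves $\Delta^{\mathbf H}_{\lambda,R}$. We write $G$ again for its reduction modulo $\hbar$.

Let $Y\subset\Delta_\lambda^{\mathbf H}$ be the sum of the joint generalized eigenspaces whose eigenvalue is an ordering of the boxes of $\mu$. It is stable under $W$ and $G$. An eigenvalue of $G$ on $Y$ is the reduction of a product
$$\prod_{(\gamma,p)}\ \prod_{q=p}^{p+k-1}(\gamma-b_q),$$
in which the points $(\gamma,p+k)$ reduce to the boxes of $\mu$. The number of factors which vanish modulo $\hbar$ is $N(\mu)-N(\lambda)=0$. Thus $G$ is invertible on $Y$.

*Step 3: conclusion.* The element
$$C=\prod_{i=1}^n\Big(\nu_{c_i}+\sum_{j<i}t_{ij}\Big)$$
is central in $\mathbb CW$. It acts on $\mathfrak X_\sigma$ by the product of the numbers $\gamma-b_p$ over the boxes $(\gamma,p)$ of $\sigma$. This scalar is nonzero if $\sigma\in\mathcal P$. We have $C=KC'$, where $C'$ commutes with $K$ and $x_n$.

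Iterating (5.2) gives $Gx_n=\sum_{a\geqslant1}x_n^aKG\,y_n^{a-1}$. Multiplying on the left by $KC'$, we find that $CG$ satisfies (5.1). So $\psi$ is a nonzero multiple of $CG$.

Suppose that $S^{\mathbf H}_\mu$ is a subquotient of $\operatorname{Ker}\beta$. Then $Y\cap\operatorname{Ker}\beta$ contains a copy of $\mathfrak X_\mu$. The operator $CG$ is injective on this copy, while $\psi=\phi\circ\beta$ vanishes on it. This is a contradiction. ∎

## 6. The functor $\mathfrak E$ is an equivalence

**6.1. Theorem.** *Let $\ell$, $n$, $\nu$, $\kappa\neq0$ and $(s_p)$ be arbitrary. Let $\Gamma\subset\mathcal P$ be convex for the orders of $\hat{\mathcal O}$ and of $\mathcal H$; for instance, let $\Gamma=\Gamma_r$. Then $\mathfrak E$ restricts to an equivalence of exact categories $\hat{\mathcal O}^\Delta[\Gamma]\to\mathcal H^\Delta[\Gamma]$. The functor*
$$j^*\mathfrak Ej_!:\hat{\mathcal O}[\Gamma]\to\mathcal H[\Gamma]$$
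*is an equivalence of highest weight categories which takes $\Delta_\lambda$ to $\Delta^{\mathbf H}_\lambda$.*

We use the following criterion. The last paragraph of its proof is a standard argument.

**6.2. Lemma.** *Let $\mathcal C$ and $\mathcal D$ be highest weight categories over $R$ with the same finite poset. Let $F:\mathcal C\to\mathcal D$ be an $R$-linear right exact functor which is exact on standardly filtered objects and satisfies $F\Delta_\lambda=\Delta_\lambda$. Let $\iota_\lambda$ denote a generator of $\operatorname{Hom}(\Delta_\lambda,\nabla_\lambda)$. Assume the following for each $\lambda$.*

*(a) In both categories $\iota_\lambda$ is injective, with a cokernel $Q_\lambda$ of finite length. In the Grothendieck groups of objects of finite length, the two classes $[Q_\lambda]$ have the same coordinates in the bases $[\Delta_\mu/\hbar\Delta_\mu]$.*

*(b) There is an epimorphism $\alpha_\lambda:F\nabla_\lambda\to\nabla_\lambda$ such that $\alpha_\lambda\circ F(\iota_\lambda)=\iota_\lambda$.*

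*Then $F$ is an equivalence, and all the $\alpha_\lambda$ are invertible.*

*Proof.* We argue by induction on the size of the poset. Let $\lambda$ be maximal. Let $\mathcal C'$ and $\mathcal D'$ be the Serre subcategories attached to the other weights. Since $F$ is right exact, it takes $\mathcal C'$ to $\mathcal D'$. By induction it is an equivalence between them, and $\alpha_\mu$ is invertible for $\mu\neq\lambda$.

The object $Q_\lambda$ lies in $\mathcal C'$. By (b), the map $\alpha_\lambda$ induces an epimorphism $FQ_\lambda\to Q_\lambda$. By (a), both sides have the same class, so this map is invertible. Compare the exact sequences
$$\Delta_\lambda\to F\nabla_\lambda\to FQ_\lambda\to0,\qquad0\to\Delta_\lambda\to\nabla_\lambda\to Q_\lambda\to0.$$
It follows that $\alpha_\lambda$ is invertible.

The higher derived functors of $F$ vanish on standardly filtered objects. They vanish on $\mathcal C'$, because the projective objects of $\mathcal C'$ are standardly filtered and $F$ is exact on $\mathcal C'$. Hence they vanish on all costandard objects.

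The group $\operatorname{Ext}^i(\Delta_\sigma,\nabla_\mu)$ is $R\,\iota_\mu$ if $i=0$ and $\sigma=\mu$, and it is zero otherwise. So $LF$ is bijective on these groups. Each standard object has a finite resolution by costandardly filtered objects. Therefore $LF$ is bijective on all Ext groups between standardly filtered objects. Let $P$ be a projective generator of $\mathcal C$. Then $FP$ is standardly filtered and $\operatorname{Ext}^1(FP,\Delta_\mu)=0$ for all $\mu$, so $FP$ is projective. It maps onto each $\Delta_\mu$, so it is a generator. Finally $\operatorname{End}(FP)=\operatorname{End}(P)$. Thus $F$ is an equivalence. ∎

**6.3. Proof of Theorem 6.1.** First let $\Gamma=\Gamma_r$, and use the ideals $I_r$ to define $j^*$ and $j_!$. The two orders agree on $\Gamma_r$, by Propositions 3.4 and 4.2(a). Consider the functor $F=j^*\mathfrak Ej_!$ over $R$. By Section 1.4 and Proposition 2.2, it is right exact, it is exact on standardly filtered objects, and it preserves the standard objects. Let us check the two conditions of Lemma 6.2.

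If $\lambda\in\Gamma_r$ and $J_{\lambda\mu}\neq0$, then $\mu\in I_r$. The functor $j^*$ kills $\Delta_\mu$ for $\mu\in I_r\setminus\Gamma_r$. So Proposition 3.2 gives, in both categories,
$$[j^*Q_\lambda]=\sum_{\mu\in\Gamma_r}J_{\lambda\mu}[j^*\Delta_\mu].$$
Condition (a) now follows from Proposition 3.4(b).

For condition (b), apply $j^*$ to the composed map
$$\mathfrak E(j_!j^*\nabla_{\lambda,R})\longrightarrow\mathfrak E(\nabla_{\lambda,R})\xrightarrow{\ \alpha_\lambda\ }\nabla^{\mathbf H}_{\lambda,R}.$$
The simple subquotients of the cokernel of $j_!j^*\nabla_{\lambda,R}\to\nabla_{\lambda,R}$ have their weights in $I_r\setminus\Gamma_r$. By Proposition 2.2(c), the same holds for the cokernel of the first arrow, so $j^*$ kills it. The functor $j^*$ kills the cokernel of the second arrow by Proposition 5.2 and Nakayama's lemma. So we get an epimorphism. It is compatible with $\iota_\lambda$, because $\alpha_\lambda\circ\mathfrak E(\iota_\lambda)$ is the identity in depth $0$.

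Thus $F$ is an equivalence over $R$. Restricting it to the objects killed by $\hbar$, and using Section 1.4(c), we get the theorem for $\Gamma_r$.

Now let $\Gamma$ be arbitrary. By the case above, $\mathfrak E$ is an equivalence $\hat{\mathcal O}^\Delta[\Gamma\cap\Gamma_r]\to\mathcal H^\Delta[\Gamma\cap\Gamma_r]$ for each $r$. By Proposition 4.2(b), elements of $\Gamma$ with different values of $N$ are incomparable. So there is no Hom and no $\operatorname{Ext}^1$ between their standard modules. Hence, on both sides, $\mathcal O^\Delta[\Gamma]$ is the direct sum of the categories $\mathcal O^\Delta[\Gamma\cap\Gamma_r]$. This proves the first claim.

The projective objects of $\mathcal O[\Gamma]$ are those of the exact category $\mathcal O^\Delta[\Gamma]$. So the right exact functor $j^*\mathfrak Ej_!$ is an equivalence on projective objects. This proves the second claim. ∎

## 7. Negative and positive levels

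**7.1. Two conditions.** We consider the following conditions on the parameters.

$(-)$ For all integers $p<q$, we have $b_q-b_p\notin\mathbb Z_{<0}$.

$(+)$ For all integers $p<q$, we have $b_q-b_p\notin\mathbb Z_{>0}$.

**7.2. Proposition.** *(a) If $(-)$ holds, then $\mathcal P$ is an ideal for $\mathbf U$ and a coideal for $\mathbf H$.*

*(b) If $(+)$ holds, then $\mathcal P$ is a coideal for $\mathbf U$ and an ideal for $\mathbf H$.*

*(c) Fix $\kappa$ and $(s_p)$. If $\kappa\notin\mathbb Q_{>0}$, there are compositions $\nu$ with arbitrarily large parts which satisfy $(-)$. If $\kappa\notin\mathbb Q_{<0}$, the same holds for $(+)$.*

*Proof.* We only need to consider weights with $|\sigma|=n$. The boxes of an element of $\mathcal P$ are high sites, and so are the positive boxes of an affine weight. Under $(-)$, the function $N'$ vanishes on high sites, and it is positive at $(b_p,p)$. So $N'=0$ on $\mathcal P$, while $N'<0$ on the other affine weights and $N'>0$ on the other $\ell$-partitions. Since $N'$ does not decrease when we go down, this proves (a).

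Part (b) is proved in the same way, with the function $\#\{q\geqslant p\,;\,b_q=\gamma\}$. It vanishes on high sites under $(+)$, and it does not increase when we go down.

For (c), let $\kappa\notin\mathbb Q_{>0}$. Choose a $\mathbb Q$-linear map $f:\mathbb C\to\mathbb Q$ with $f(1)=1$ and $f(\kappa)\leqslant0$. Given a large integer $B$, choose $\nu$ such that $-B\leqslant f(b_p)<1-B$ for $1\leqslant p\leqslant\ell$. Then $f(b_q-b_p)>-1$ for all $p<q$, which gives $(-)$. For $(+)$, take $f(\kappa)\geqslant0$. ∎

Let $\mathcal A\subset\hat{\mathcal O}$ be the category of the modules of finite length whose composition factors are of the form $S_\lambda$ with $\lambda\in\mathcal P$. Let $\mathcal H^{fg}\subset\mathcal H$ be the category of finitely generated modules.

**7.3. Corollary.** *(a) Assume that $\nu_p\geqslant n$ for all $p$, and that $\mathcal A$ contains $\Delta_\lambda$ for all $\lambda\in\mathcal P$. The latter holds under $(-)$. Then $\mathfrak E:\mathcal A\to\mathcal H^{fg}$ is an equivalence of highest weight categories.*

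*(b) Assume $(-)$, with $\nu$ arbitrary. Then $\mathfrak E:\mathcal A\to\mathcal H^{fg}$ is fully faithful. It takes the projective cover of $S_\lambda$ in $\mathcal A$ to the projective cover of $S^{\mathbf H}_\lambda$. It identifies $\mathcal A$ with the quotient of $\mathcal H^{fg}$ by the Serre subcategory generated by the modules $S^{\mathbf H}_\mu$ with $\mu\notin\mathcal P$.*

*Proof.* In both cases $\mathcal P$ is an ideal for $\mathbf U$ and a coideal for $\mathbf H$. So $\mathcal A=\hat{\mathcal O}[\mathcal P]$, and $\mathcal H[\mathcal P]$ is the quotient category in (b). The functor $j^*\mathfrak E$ is an equivalence by Theorem 6.1. The map $j_!j^*\mathfrak E\to\mathfrak E$ is invertible on the projective objects of $\mathcal A$, hence on $\mathcal A$ by right exactness. Finally, $j_!$ is fully faithful and preserves projective covers. ∎

**7.4. Corollary.** *Assume $(+)$. Then $\mathfrak E$ is exact on the whole category $\hat{\mathcal O}$. It takes $S_\lambda$ to $S^{\mathbf H}_\lambda$ if $\lambda\in\mathcal P$, and to $0$ otherwise. It induces an equivalence from the Serre quotient $\hat{\mathcal O}[\mathcal P]$ to the Serre subcategory $\mathcal H[\mathcal P]$ of $\mathcal H^{fg}$. This subcategory is all of $\mathcal H^{fg}$ if $\nu_p\geqslant n$ for all $p$.*

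*Proof.* Take for $I$ the set of all affine weights. If $M$ is standardly filtered, then $j_!j^*M\to M$ is injective, and its cokernel has a standard flag with weights outside $\mathcal P$. So $\mathfrak Ej_!j^*M=\mathfrak EM$. Both functors are right exact and commute with direct sums. Every module has a presentation by direct sums of standardly filtered modules. Hence $\mathfrak E=(\mathfrak Ej_!)\circ j^*$. Now $j^*$ is exact, and by Theorem 6.1 the functor $\mathfrak Ej_!$ is an equivalence onto the Serre subcategory attached to $\mathcal P$. ∎

**7.5. Remarks.** (a) Let $\kappa=-e$ with $e\in\mathbb Z_{>0}$, and let $s_p=\nu_p$ for $1\leqslant p\leqslant\ell$. Then $b_1=\dots=b_\ell=0$, so $(-)$ holds, and $\mathcal A$ is the truncated category of [VV, sec. 8]. For $\nu_p\geqslant n$, Corollary 7.3(a) gives the equivalence of [VV, conj. 8.8] and [RSVV, thm. 6.9] by an explicit functor. The dictionary between the parameters is (1.2). It amounts to reading [VV, (8.2)] with $(-s_\ell,\dots,-s_1)$ in place of $s$.

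(b) By Proposition 7.2(c), for any parameters with $h\neq0$ we can choose $\nu$ so that Corollary 7.3(a) or Corollary 7.4 realizes all of $\mathcal H^{fg}$.

(c) For $\ell=1$, condition $(-)$ means that $\kappa\notin\mathbb Q_{>0}$, and condition $(+)$ means that $\kappa\notin\mathbb Q_{<0}$. So the two corollaries describe Suzuki's functor for every $m$ and every $\kappa\neq0$. In particular, [VV, thm. A.5.1] holds without its restriction on the Hecke parameter.

## 8. The functor $\mathfrak E$ and the projective modules

In this section we take the parameters of [VV], as in Remark 2.3(a), with $\kappa\notin\mathbb Q_{\geqslant0}$. Thus
$$s_{p+1}-s_p=(m-\kappa)/\ell-\nu_p,\qquad b_{p+1}-b_p=(m-\kappa)/\ell-\nu_{p+1}.$$
For $\mu\in\mathcal P$, let ${}^B\!P_\mu$ be the projective cover of $S_\mu$ in a sufficiently large truncation of $\hat{\mathcal O}$, as in [VV, sec. 5.5]. It has a finite standard flag, with multiplicities given by BGG reciprocity. Conjecture 7.10 of [VV] states that $\mathfrak E({}^B\!P_\mu)$ is the projective cover of $S^{\mathbf H}_\mu$.

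**8.1. Proposition.** *(a) The conjecture holds under $(-)$. In particular, it holds if $\kappa\notin\mathbb Q$, or if $\kappa\in\mathbb Q$ and $\nu_p\leqslant(m-\kappa)/\ell$ for all $p$.*

*(b) Let $e\geqslant1$ be an integer. The conjecture is false for*
$$\kappa=-e,\qquad n=1,\qquad\ell=2e+6,\qquad\nu=(1,1,1,3,1,2,1,1,\dots,1).$$

*Proof.* (a) Since $\mathcal P$ is an ideal, ${}^B\!P_\mu$ has a submodule with a standard flag whose weights lie outside $\mathcal P$, and the quotient is the projective cover of $S_\mu$ in $\mathcal A$. The functor $\mathfrak E$ kills this submodule. Now apply Corollary 7.3(b).

(b) We have $(m-\kappa)/\ell=3/2$. Up to a common constant, the first seven blocks of $\chi+\rho$ are
$$\big(0\ \big|\ \tfrac12\ \big|\ 1\ \big|\ \tfrac32,\tfrac12,-\tfrac12\ \big|\ 0\ \big|\ \tfrac12,-\tfrac12\ \big|\ 0\big).$$
Let $\lambda$ and $\mu$ consist of one box, in the first and in the seventh component respectively. We claim that $[\Delta_\lambda:S_\mu]=2$.

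The operator $\Theta$ shows that $S_\mu$ can only occur in depth $6$. So the two highest weights differ by a root of the Levi subalgebra $\mathfrak{gl}_{10}$ on the first ten coordinates. The multiplicity can therefore be computed in the parabolic Verma module of $\mathfrak{gl}_{10}$. The class of this module is an alternating sum of Verma modules over the group $\mathfrak S_3\times\mathfrak S_2$, which permutes half-integer entries.

The multiplicities in Verma modules depend only on the integral Weyl group [So], which here is $\mathfrak S_4\times\mathfrak S_6$. They are products of the multiplicities for the integer entries and for the half-integer entries. The weights $\lambda$ and $\mu$ have the same half-integer entries, and a nontrivial element of $\mathfrak S_3\times\mathfrak S_2$ lowers them strictly. So only the identity contributes.

The integer entries are $(1,1,0,0)$ for $\lambda$ and $(0,1,0,1)$ for $\mu$. By the Kazhdan–Lusztig formula for $\mathfrak{gl}_4$, the multiplicity is the value at $1$ of $P_{1,4231}(q)=1+q$. This proves the claim.

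Thus $\Delta_\lambda$ occurs twice in a standard flag of ${}^B\!P_\mu$, and $\Delta_\lambda^{\mathbf H}$ occurs twice in a standard flag of $\mathfrak E({}^B\!P_\mu)$. But for $n=1$ a standard $\mathbf H$-module is one-dimensional in each depth, so $[\Delta_\lambda^{\mathbf H}:S^{\mathbf H}_\mu]\leqslant1$. By BGG reciprocity, $\mathfrak E({}^B\!P_\mu)$ is not the projective cover of $S_\mu^{\mathbf H}$. ∎

**8.2. Remark.** The same example disproves the multiplicity formula [VV, (7.3)]. It is consistent with Theorem 6.1: we have $b_3=s_1=s_7$, so $N(\lambda)\neq N(\mu)$.

## A. Appendix

**A.1. Proof of Proposition 2.2(a).** For $\zeta\in\mathfrak g_k$, the invariance of the trace form gives
$$\sum_{\xi\in\mathfrak g_a}\xi^*\otimes\xi\zeta=\sum_{\eta\in\mathfrak g_{a+k}}\zeta\eta^*\otimes\eta,\qquad\sum_{\xi\in\mathfrak g_a}\xi^*\otimes\zeta\xi=\sum_{\eta\in\mathfrak g_{a+k}}\eta^*\zeta\otimes\eta.\tag{A.1}$$
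Let $w\in(V^*)^{\otimes n}$ have $i$-th colour $p$, and let $j\neq i$. From (1.1) and (2.1) we get
$$D_i(x_j^kw)=-\sum_{a=1}^kx_i^{a-1}x_j^{k-a}\sum_{\xi\in\mathfrak g_a}w\xi_i^*\xi_j,\tag{A.2}$$
$$D_i(x_i^kw)=(s_p-s_{p+k})x_i^{k-1}w+\sum_{j\neq i}\sum_{a=1}^kx_i^{a-1}x_j^{k-a}\sum_{\eta\in\mathfrak g_{a-k}}w\eta_i^*\eta_j.\tag{A.3}$$
Write $y_i=D_i+\mathsf A_i$ for the operator (2.2) on $X\otimes M$.

*The operator $y_i$ descends to $\mathfrak E(M)$.* Let $k\geqslant0$, $\zeta\in\operatorname{Hom}(V_p,V_{p+k})$ and $w\in X$. In $\mathsf A_i(w\otimes\zeta^{(-k)}v)$, commute $\zeta^{(-k)}$ past $\xi^{(a)}$, and move all non-positive modes across the tensor sign. By (A.1), the extra terms with a positive mode cancel. So in $\mathfrak E(M)$ we have
$$\mathsf A_i(w\otimes\zeta^{(-k)}v)-\mathsf A_i(w\cdot\zeta^{(-k)}\otimes v)=T(w)\otimes v,$$
$$T(w)=\sum_{a=1}^k\sum_{j=1}^nx_i^{a-1}x_j^{k-a}\sum_{\xi\in\mathfrak g_a}w\xi_i^*[\xi,\zeta]_j+x_i^{k-1}\sum_{\xi\in\mathfrak g_k}\omega_k(\xi,\zeta)\,w\xi_i^*.$$
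A computation with matrix units gives
$$\sum_{a=1}^k\sum_{\xi\in\mathfrak g_a}\xi^*[\xi,\zeta]=(\nu_p+\dots+\nu_{p+k-1})\zeta-(k/\ell)\operatorname{tr}(\zeta)\operatorname{id}_V.$$
By (1.4), the terms with $j=i$ and the last sum in $T(w)$ therefore add up to $(s_p-s_{p+k})x_i^{k-1}w\zeta_i$.

It remains to check that
$$D_i(w\cdot\zeta^{(-k)})-(D_iw)\cdot\zeta^{(-k)}=T(w).$$
Both sides are $\mathbb C[x_1,\dots,x_n]$-linear in $w$, because $[D_i,x_j]\in\mathbb CW$ commutes with $\zeta^{(-k)}$. So we may assume that $w\in(V^*)^{\otimes n}$. The left hand side is then $\sum_jD_i(x_j^kw\zeta_j)$. By (A.2), the summands with $j\neq i$ give the terms $-w\xi_i^*(\zeta\xi)_j$ of $T(w)$. By (A.3) and (A.1), the summand with $j=i$ gives the terms $w\xi_i^*(\xi\zeta)_j$ and the term $(s_p-s_{p+k})x_i^{k-1}w\zeta_i$.

*The relations hold.* The operators $\mathsf A_i$ commute with the $x_j$, and they transform under $W$ as the $y_i$ do. So all the relations of $\mathbf H$ hold, except possibly $[y_i,y_j]=0$. The commutator
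$$[[y_i,y_j],x_k]=[y_i,[y_j,x_k]]-[y_j,[y_i,x_k]]$$
is a $\mathbb CW$-linear combination of $y_1,\dots,y_n$. Its coefficients vanish, by the PBW theorem for $\mathbf H$. So it suffices to evaluate $[y_i,y_j]$ on $w\otimes v$ with $w\in(V^*)^{\otimes n}$. By (A.2) and (A.1),
$$D_i\mathsf A_j(w\otimes v)=-\sum_{a,a'\geqslant1}x_i^{a-1}x_j^{a'-1}\sum_{\xi\in\mathfrak g_a,\ \zeta\in\mathfrak g_{a'}}w\xi_i^*\zeta_j^*\otimes(\xi\zeta)^{(a+a')}v.$$
The same formula holds for $D_j\mathsf A_i$, with $\zeta\xi$ in place of $\xi\zeta$. Hence $D_i\mathsf A_j-D_j\mathsf A_i+[\mathsf A_i,\mathsf A_j]$ kills $w\otimes v$. ∎

**A.2. Proof of Proposition 3.2.** Regard $\kappa,s_1,\dots,s_\ell$ as indeterminates, and let $\mathbf S$ be the polynomial ring which they generate. Let $\det_{\sigma,d}\in\mathbf S$ be the determinant of $\iota_\lambda$ on the multiplicity space of $E_\sigma$ in depth $d$.

First we compute its degree. Identify $\Delta_\lambda$ with $\mathbf S\otimes S(\mathfrak n^-)\otimes E_\lambda$ by symmetrization. The parameters enter only in the brackets $[\mathfrak n^+,\mathfrak n^-]$, linearly, and through a term in $A^0$. So the contravariant form pairs $S^j(\mathfrak n^-)\otimes E_\lambda$ with $S^{j'}(\mathfrak n^-)\otimes E_\lambda$ by polynomials of degree at most $\min(j,j')$. For $j=j'$, the part of degree $j$ is the form obtained from the relations
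$$[\xi^{(a)},\zeta^{(-a')}]=\delta_{a,a'}(s_p-s_{p+a})\operatorname{tr}(\xi\zeta),\qquad\text{respectively}\qquad[y_i,x_{i'}]=\delta_{i,i'}(s_{c_i}-s_{c_i+1}),$$
where $\zeta\in\operatorname{Hom}(V_p,V_{p+a'})$. This form is nondegenerate, because $s_p-s_{p+a}\neq0$ in $\mathbf S$ for $a>0$. Hence $\det_{\sigma,d}\neq0$, and Newton's identity gives
$$\sum_{\sigma,d}\deg({\det}_{\sigma,d})[E_\sigma]\langle d\rangle=\sum_jj\,[S^j(\mathfrak n^-)][E_\lambda]=\sum_{\mu,d}m_{\lambda\mu d}\operatorname{ch}\Delta_\mu\langle d\rangle.\tag{A.4}$$

Next, let $\mathfrak p\subset\mathbf S$ be a prime ideal of height one. The cokernel of $\iota_\lambda$ over $\mathbf S_{\mathfrak p}$ has the character $\sum_{\sigma,d}\operatorname{ord}_{\mathfrak p}(\det_{\sigma,d})[E_\sigma]\langle d\rangle$. The operator $\Theta$ acts on it in depth $d$ by $\theta(\lambda)+d\kappa/\ell$. So a copy of $E_\mu$ in depth $d$ which is killed by $\mathfrak n^+$, in any subquotient, forces $F_{\lambda\mu d}\in\mathfrak p$. By the usual triangularity argument, this character is thus a locally finite integer combination of the characters $\operatorname{ch}\Delta_\mu\langle d\rangle$ with $d>0$ and $F_{\lambda\mu d}\in\mathfrak p$.

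For $d>0$ the polynomial $F_{\lambda\mu d}$ has degree exactly one. So it lies in exactly one such prime $\mathfrak p$, which it generates. Sum the above expansions over all $\mathfrak p$ and compare with (A.4). Since the characters of the shifted standard modules are linearly independent, the coefficient of $\operatorname{ch}\Delta_\mu\langle d\rangle$ is $m_{\lambda\mu d}$. Therefore, up to a nonzero constant,
$${\det}_{\sigma,d'}=\prod_{\mu,\ d>0}F_{\lambda\mu d}^{\ m_{\lambda\mu d}\,[(\Delta_\mu)_{d'-d}\,:\,E_\sigma]}.$$

Finally we specialize to $R$. The coefficient of $\hbar$ in $F_{\lambda\mu d}$ is $d/\ell+\sum_{p=1}^\ell(|\lambda_p|-|\mu_p|)u_p$, which is nonzero. So $F_{\lambda\mu d}$ has valuation $1$ if it vanishes at $\hbar=0$, and valuation $0$ otherwise. The proposition follows. ∎
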